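\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal{H}^{m-1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\title[Regularity for $p$-Laplace equations as $p\to1$]{Higher order regularity for $p$-Laplace equations as $p\to 1$ and the critical dimension seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in dimension $n\le 7$, the stress field $|\nabla u|^{p-2}\nabla u$ of a $p$-harmonic function satisfies a H\"older estimate whose exponent $\alpha$ and constant do not depend on $p\in(1,2]$. Hence $p$-harmonic functions have at least $\alpha/(p-1)$ continuous derivatives, which is the rate found in the plane by Iwaniec and Manfredi. For $p$ close to $1$ we deduce the Calder\'on-Zygmund and Schauder theorems for the solution itself, up to the boundary, under Dirichlet or Neumann conditions. The restriction on the dimension is sharp: for $n\ge 8$ and every $p\neq2$ there is a $p$-harmonic function that is not of class $C^4$.
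\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the second and higher derivatives of weak solutions to
\begin{equation}\label{EP}
-\Delta_p u=f
\end{equation}
in a bounded domain $\Omega\subset\R^n$, for $1<p\le2$. We denote the stress field by
\[
V:=|\nabla u|^{p-2}\nabla u .
\]
A solution under the Dirichlet condition is a function $u\in W^{1,p}_0(\Omega)$ such that
\begin{equation}\label{weak}
\int_\Omega V\cdot\nabla\varphi\,dx=\int_\Omega f\varphi\,dx
\end{equation}
for all $\varphi\in C_c^\infty(\Omega)$. For the Neumann condition we ask that $u\in W^{1,p}(\Omega)$ and that \eqref{weak} holds for all $\varphi\in C^\infty(\overline\Omega)$. If $\Omega$ is of class $C^2$ and $f\in L^q(\Omega)$ with $q>n$, then $\nabla u$ is H\"older continuous in $\overline\Omega$, see \cite{Ant,DiB,Lew,Lieb,Tol}. The exponent given by these proofs degenerates as $p\to1$.

\medskip

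For the Laplacian, $f\in L^q$ gives $u\in W^{2,q}$ and $f\in C^{k,\mu}$ gives $u\in C^{k+2,\mu}$. The basic question is how much of this survives at the critical points of $u$ when $p\ne2$. Cianchi and Maz'ya \cite{CiMa} proved that $f\in L^2$ gives $V\in W^{1,2}$. Locally, the exponent $2$ can be replaced by any $q\in(1,2+\sigma_0)$, for a small $\sigma_0=\sigma_0(n,p)$, see \cite{DKM,GuMo}. Montoro, Muglia and Sciunzi \cite{MMS} carried the weighted estimates of \cite{DS} up to the boundary and obtained, for $p<3$ and $f\in W^{1,1}\cap L^q$ with $q>n$,
\[
u\in W^{2,2}(\Omega).
\]
Large exponents $q$ and higher derivatives have been reached by perturbing the Laplacian, for $p$ in a neighbourhood of $2$ that depends on the regularity sought \cite{GuMo,ISV,MeRS}.

The plane is much better understood, thanks to complex analysis. Iwaniec and Manfredi \cite{IM} showed that the optimal order of smoothness of planar $p$-harmonic functions is
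\begin{equation}\label{IM}
\frac16\left(7+\frac1{p-1}+\sqrt{1+\frac{14}{p-1}+\frac1{(p-1)^2}}\right),
\end{equation}
which behaves like $\frac{1}{3(p-1)}$ as $p\to1$. Quantitative estimates are in \cite{BDW,MSTU}. In higher dimensions there has been recent progress on the H\"older exponent of the gradient for $p$ slightly larger than $2$ \cite{LL,Oh}, for large $p$ \cite{MWZ} and for $p=\infty$ \cite{OAI}; see also the examples in \cite{KS}. To our knowledge, however, for $n\ge3$ there was no $p\neq2$ for which $p$-harmonic functions were known to have bounded second derivatives.

\medskip

We show that the planar behaviour as $p\to1$ persists exactly up to dimension seven. Everything follows from an estimate for the stress field.

\begin{theorem}\label{Main}
Let $2\le n\le7$. There exist $\alpha\in(0,1/3]$ and $C>0$, depending only on $n$, such that for every $p\in(1,2]$ and every $p$-harmonic function $u$ in $B_1\subset\R^n$,
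\[
\big\||\nabla u|^{p-2}\nabla u\big\|_{C^{0,\alpha}(B_{1/2})}\le C\int_{B_1}|\nabla u|^{p-1}\,dx .
\]
\end{theorem}

From now on $\alpha$ denotes this exponent. Since it does not depend on $p$, the gradient vanishes at least to order $\alpha/(p-1)$ at every critical point. This gives the following.

\begin{theorem}\label{Smooth}
Let $2\le n\le7$ and $1<p\le2$. Every $p$-harmonic function in an open subset of $\R^n$ is of class $C^k$ for all integers
\[
k<1+\frac{\alpha}{p-1}.
\]
Moreover, a $p$-harmonic function in $\R^n$ with $|\nabla u(x)|=o(|x|^{\alpha/(p-1)})$ at infinity is affine.
\end{theorem}

For $p$ close to $1$ we then recover the conclusions of the linear theory for $u$ itself. No assumption is made on the sign of $f$ or on the critical set.

\begin{theorem}\label{Global}
Let $2\le n\le7$ and let $u$ be a weak solution of \eqref{EP} under the Dirichlet or the Neumann condition.
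\begin{itemize}
\item[(i)] If $\Omega$ is of class $C^2$, $n<q<\infty$ and $p-1<\min\{\alpha,1-n/q\}$, then
\[
f\in L^q(\Omega)\quad\Longrightarrow\quad u\in W^{2,q}(\Omega).
\]
\item[(ii)] Let $k\ge0$ be an integer and $\mu\in(0,1)$. If $\Omega$ is of class $C^{k+2,\mu}$ and $p-1<\alpha/(k+2)$, then
\[
f\in C^{k,\mu}(\overline\Omega)\quad\Longrightarrow\quad u\in C^{k+2,\mu}(\overline\Omega).
\]
\end{itemize}
\end{theorem}

In particular, for each fixed $p<1+\alpha$, statement (i) holds for all $q\in[3n/2,\infty)$.

Theorem \ref{Main} also passes to the limit $p=1$. There $p$-harmonic functions converge to functions of least gradient, and their stress fields converge weakly to a bounded measurable calibration \cite{Ju,MRS}. In low dimensions this calibration is H\"older continuous.

\begin{corollary}\label{Calib}
Let $2\le n\le7$ and $g\in W^{1,2}(\Omega)$, and let $V_p$ be the stress field of the $p$-harmonic function with boundary values $g$. Along a sequence $p\to1$, the fields $V_p$ converge locally uniformly to a field $z\in C^{0,\alpha}_{loc}(\Omega;\R^n)$ with
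\[
|z|\le1,\qquad \dv z=0,\qquad \int_\Omega z\cdot\nabla g\,dx=\inf_{v\in g+W^{1,1}_0(\Omega)}\int_\Omega|\nabla v|\,dx .
\]
\end{corollary}

Theorems \ref{Main} and \ref{Smooth} both fail from dimension eight on.

\begin{theorem}\label{Eight}
Let $n\ge8$. For every $p\in(1,\infty)$ there is a $p$-harmonic function $u_p$ in $B_1$, with stress field $V_p$, such that
\[
V_p(0)=0,\qquad \sup_{B_r}|V_p|\ge r^{3(p-1)}\quad(0<r<1),\qquad \sup_{1<p\le2}\int_{B_1}|V_p|\,dx<\infty .
\]
In particular the fields $V_p$ are not equicontinuous as $p\to1$. If $p\neq2$, then $u_p$ is not of class $C^4$ in any neighbourhood of the origin.
\end{theorem}

\begin{remark}\textbf{Sharpness and scope.}
A planar solution is a solution in every dimension. So, by \eqref{IM}, the rate $1/(p-1)$ in Theorem \ref{Smooth} is optimal, and $\alpha$ cannot exceed $1/3$. Our $\alpha$ comes from a compactness argument and is not explicit. Thus we do not decide whether $p$-harmonic functions are $C^2$ in the whole range $1<p<2$. For $n=2$, conjugation turns Theorem \ref{Main} into a $C^{1,\alpha}$ estimate that is uniform for large exponents, whose limit case is the theorem of Evans and Savin \cite{ES}. For $n\geq3$ there is no such duality between scalar equations.
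\end{remark}

Let us describe the idea of the proof. We study separately the direction $\nu$ and the modulus $\rho$ of $V$. The direction solves a closed system whose ellipticity across the level sets of $u$ is only $p-1$. However, if $\nu$ takes different values at two points, then the two tangent hyperplanes together span the whole space. A doubling of variables, in the spirit of Ishii and Lions \cite{IL}, turns this remark into an oscillation decay for $\nu$ that is uniform in $p$. Conservation of flux then controls $\rho$. Here we can afford to lose any power of $p-1$ in the estimates for $|\nabla u|$, because $\rho=|\nabla u|^{p-1}$ and $(p-1)^{p-1}\to1$. These steps work in every dimension, but they need $\nu$ to have small oscillation to begin with. This last property comes from a blow-up, in which the level sets converge to entire area minimizing hypersurfaces. It is the only place where $n\le7$ is used.

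\section{Solutions without critical points}

In Sections 2--5 we work in $\R^m$, $m\ge2$, and we set
\[
\eps:=p-1\in(0,1/2].
\]
Eventually we will take $m=n+1$. In these sections $c$ and $C$ denote positive constants that depend \emph{only on $m$}. Note that $C\eps^{-C}$ is bounded by a quantity of the form $\eps^{-C}$. We write $x=(x',x_m)$, $u_i=\partial_iu$ and $\nabla'u=(u_1,\dots,u_{m-1})$.

By a \emph{regular solution} we mean a $p$-harmonic function whose gradient never vanishes. Such a function is smooth, and we put
\[
w:=|\nabla u|,\qquad \nu:=\frac{\nabla u}{w},\qquad \rho:=w^\eps,\qquad A=A(\nu):=I-(1-\eps)\,\nu\otimes\nu .
\]
Then $V=\rho\nu$, and the equation $\dv V=0$ can be written in either of the forms
\begin{equation}\label{eq}
A:D^2u=0,\qquad\qquad \dv\nu=-\eps\,\nu\cdot\nabla\log w .
\end{equation}
We use freely the invariance under rigid motions, dilations and multiplication by positive constants. Critical points are removed by adding one variable, a device familiar from the level set flow \cite{ESp}.

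\begin{lemma}\label{approx}
Let $u$ be $p$-harmonic near $\overline B_1\subset\R^n$. There are regular solutions $U^\eta$, defined near the closed unit ball of $\R^{n+1}$ and with $\partial_{n+1}U^\eta>0$, that converge in $C^1$ on this ball to $(x,t)\mapsto u(x)$ as $\eta\to0$.
\end{lemma}

\begin{proof}
Let $B$ be a slightly larger ball and let $u^\eta$ minimize $\int_B(\eta^2+|\nabla v|^2)^{p/2}$ in $u+W^{1,p}_0(B)$. Then $U^\eta(x,t):=u^\eta(x)+\eta t$ is $p$-harmonic in $B\times\R$. Comparison with $u$ shows that $u^\eta$ is bounded in $W^{1,p}(B)$ and that every weak limit minimizes the $p$-energy, hence equals $u$. The interior $C^{1,\gamma}$ estimates for fixed $p$ give the convergence in $C^1$.
\end{proof}

Next we record some classical estimates, checking that the constants are at most polynomial in $1/\eps$. The first one is De Giorgi's iteration, as in \cite{DiB}.

\begin{lemma}\label{DG}
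Let $u$ be a regular solution in $B_1$ with $w\le1$. For all $\xi\in\R^m$ with $|\xi|\le1$,
\[
\sup_{B_{1/2}}|\nabla u-\xi|\le\eps^{-C}\Big(\int_{B_{3/4}}|\nabla u-\xi|\,dx\Big)^{\frac1{m+1}} .
\]
\end{lemma}

\begin{proof}
Fix a unit vector $e$ and, for $k\ge-1$, let $v_k:=(\partial_eu-k)_+\le2$. The field $\partial_eV=w^{\eps-1}A\nabla\partial_eu$ is divergence free, and $w^{\eps-1}A\ge\eps I$. Hence, for a cut-off function $\zeta$,
\[
\eps\int\zeta^2|\nabla v_k|^2\le-\int v_k\,\partial_eV\cdot\nabla\zeta^2=\int V\cdot\partial_e(v_k\nabla\zeta^2).
\]
Since $|V|\le1$, Young's inequality gives
\[
\int\zeta^2|\nabla v_k|^2\le C\eps^{-2}\int_{\{v_k>0\}}\big(|\nabla\zeta|^2+|D^2\zeta|\big).
\]
Set $a(k,r):=|\{\partial_eu>k\}\cap B_r|$. For $h>k$ and $\frac12\le r<R\le\frac34$, the Sobolev inequality in $W^{1,1}$, applied to $\zeta v_k$, yields
\[
(h-k)\,a(h,r)^{\frac{m-1}m}\le\frac{C}{\eps(R-r)}\,a(k,R).
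\]
For $d>0$ let $b_j:=(\eps d)^{-m}a(\xi\cdot e+2d-2^{-j}d,\ \frac12+2^{-j-2})$. Then $b_{j+1}\le(C4^jb_j)^{m/(m-1)}$, so $b_j\to0$ if $b_0\le c$. By Chebyshev's inequality this is the case when $d^{m+1}\ge C\eps^{-m}\int_{B_{3/4}}|\nabla u-\xi|$. For such $d$ we get $\partial_eu\le\xi\cdot e+2d$ in $B_{1/2}$.
\end{proof}

\begin{lemma}\label{poly}
There is $C_0=C_0(m)$ such that the following holds for regular solutions.
\begin{itemize}
\item[(a)] If $w\le1$ in $B_1$, then $\displaystyle\osc_{B_{1/2}}\nabla u\le\eps^{-C}\sup_{B_1}|\nabla'u|^{\frac1{m+1}}$.
\item[(b)] $\displaystyle r\,w(x)\le\eps^{-C}\osc_{B_r(x)}u$.
\item[(c)] If $|\nabla'u|\le\eps^{C_0}\max\{w,w(x)\}$ in $B_r(x)$, then $|\nabla u-\nabla u(x)|\le w(x)/2$ in $B_{r/4}(x)$.
\end{itemize}
\end{lemma}

A sharper form of (b) follows from \cite{KN,Mo}; we will not need it.

\begin{proof}
By \eqref{eq} we have $|\Delta u|\le(1-\eps)|D^2u|$. Therefore
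\[
\eps|D^2u|^2\le|D^2u|^2-(\Delta u)^2=2\sum_{i<j}\big[\partial_j(u_iu_{ij})-\partial_i(u_iu_{jj})\big].
\]
Only indices $i<m$ occur in the sum. Integrating against $\zeta^2$ we find $\|D^2u\|_{L^2(B_{3/4})}\le C\eps^{-1}\sup_{B_1}|\nabla'u|$. Now (a) follows from Poincar\'e's inequality and Lemma \ref{DG}. We fix $C_0$ so that the right-hand side in (a) is at most $1/20$ when $|\nabla'u|\le\eps^{C_0}$.

For (b) and (c) we may assume that $B_r(x)=B_1$ and that $u$ is regular near $\overline B_1$. Let $y$ maximize $(1-|\cdot|)\,w$ and put $d:=1-|y|$. Then $w(y)\ge d\,w(y)\ge w(0)$, and
\[
v(z):=\frac{u(y+dz/2)}{d\,w(y)}
\]
satisfies $|\nabla v|\le1$ in $B_1$ and $|\nabla v(0)|=1/2$. Lemma \ref{DG} with $\xi=0$ gives $\int_{B_{3/4}}|\nabla v|^p\ge\eps^C$. Testing the equation with $\zeta\,(v-v(0))$ gives $\int_{B_{3/4}}|\nabla v|^p\le C\osc_{B_1}v$. This proves (b).

Under the assumption of (c) we have $|\nabla'v|\le\eps^{C_0}$, so the oscillation of $\nabla u$ in $\overline B_{d/4}(y)$ is at most $w(y)/10$. If $|y|\ge d/4$, moving $y$ by $d/4$ towards the origin multiplies $(1-|\cdot|)\,w$ by at least $\frac54\cdot\frac9{10}>1$, which is impossible. Hence $0\in B_{d/4}(y)$ and $w(y)\le\frac{10}9w(0)$. By the choice of $y$, it follows that $w\le3w(0)$ in $B_{1/2}$. We conclude by applying (a) in $B_{1/2}$.
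\end{proof}

\section{The linearized equation for the direction field}

As in the work on De Giorgi's conjecture (see e.g.\ \cite{AC}), we divide solutions of the linearized equation by a positive derivative. Where $u_m>0$ we set
\[
P:=\frac{\nabla'u}{u_m},\qquad |DP|_A^2:=\sum_{i}A\nabla P_i\cdot\nabla P_i .
\]

\begin{lemma}\label{lin}
Let $u$ be a regular solution. Where $\nu_m\ge1/2$ there is a vector field $b$, with $|b|\le C|DP|_A$, such that the operator $\mathcal L:=A:D^2+b\cdot\nabla$ satisfies
\[
\mathcal LP=0,\qquad \mathcal L(1/u_m)=0,\qquad \mathcal L|P|^2=2|DP|_A^2 .
\]
\end{lemma}

\begin{proof}
Let $\Pi:=I-\nu\otimes\nu$. Then $D\nu=\Pi D^2u/w$ and $D\nu\,\nu=\Pi\nabla\log w$. Differentiating $A:D^2u=0$, we see that the functions $u_i$ are annihilated by
\[
A:D^2-2(1-\eps)(D\nu\,\nu)\cdot\nabla ,
\]
and so is the constant $1$. Their quotients by $u_m$ are therefore annihilated by $\mathcal L$, if we take
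\[
b:=-2(1-\eps)D\nu\,\nu+2A\nabla\log u_m .
\]
By \eqref{eq}, $A\nabla\log w=D\nu\,\nu-(\dv\nu)\nu$. Since $u_m=w\nu_m$, we obtain
\[
b=2\eps\,D\nu\,\nu-2(\dv\nu)\,\nu+2\nu_m^{-1}A\nabla\nu_m .
\]
Now $\dv\nu=\tr(D\nu\,\Pi)$ and $|D\nu|_A^2=|D\nu\,\Pi|^2+\eps|D\nu\,\nu|^2$. Hence $|b|\le C|D\nu|_A$. Finally $|D\nu|_A\le|DP|_A$, because $\nu=(P,1)/\sqrt{1+|P|^2}$ is a $1$-Lipschitz function of $P$.
\end{proof}

In the doubling of variables we replace $\log|z|$ by
\[
\psi(z):=\tfrac14\log\big[(|z'|^2+2z_m^2)(2|z'|^2+z_m^2)\big],\qquad z\ne0 .
\]
Clearly $|z|\le e^{\psi}\le2|z|$, $|\nabla\psi|\le C|z|^{-1}$ and $|D^2\psi|\le C|z|^{-2}$. The reason for this choice is that, with $v:=(z',0)/|z'|$,
\begin{equation}\label{psi}
\partial_{vv}\psi\le-\frac1{18|z|^2}\quad\text{if }|z_m|\le|z'|,\qquad
\partial_{mm}\ps\le-\frac1{18|z|^2}\quad\text{if }|z'|\le|z_m|.
\end{equation}
Indeed, let $s:=z_m^2/|z'|^2\le1$ and $h(t):=(t-1)/(t+1)^2$, which is increasing on $[0,3]$. Then $2|z'|^2\partial_{vv}\psi=h(2s)+h(s/2)\le h(2)+h(1/2)=-1/9$. The second inequality is symmetric.

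The next lemma provides the ellipticity that each of two matrices $A(\nu)$, $A(\tilde\nu)$ lacks on its own.

\begin{lemma}\label{matrix}
There are $\Lambda\ge1$ and $\theta_0\in(0,\frac1{10\Lambda}]$, depending only on $m$, with the following property. Let $0<\theta\le\theta_0$ and $\eps\le\theta_0^2$, and set
\[
\tau:=\Lambda\sqrt{\theta^2+\eps},\qquad T=T_\theta:=\operatorname{diag}(1,\dots,1,\tau).
\]
Let $\nu,\tilde\nu$ be unit vectors within distance $\theta$ from $e_m$, with $|\nu-\tilde\nu|\ge\theta/20$, and let $z\neq0$. Then there are matrices $S,\tilde S$, of norm at most $C$, such that
\[
SS^t=T^{-1}A(\nu)T^{-1},\qquad \tilde S\tilde S^t=T^{-1}A(\tilde\nu)T^{-1},
\]
and $E:=S-\tilde S$ satisfies $\tr\big(E^tD^2\psi(z)E\big)\le-c|z|^{-2}$.
\end{lemma}

\begin{proof}
For an orthogonal matrix $Q$ let
\[
S:=T^{-1}\big(I-(1-\sqrt\eps)\,\nu\otimes\nu\big),\qquad \tilde S:=T^{-1}\big(I-(1+\sqrt\eps)\,\tilde\nu\otimes\tilde\nu\big)Q .
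\]
These matrices have the required products. Their first $m-1$ rows are those of $I$ and of $Q$, up to $O(\theta)$. Their last rows have length at most $1/\Lambda$, since $A_{mm}\le\theta^2+\eps$.

If $|z_m|\le|z'|$, take $Q=I-2v\otimes v$. Then $E=2v\otimes v+O(\theta+1/\Lambda)$, and \eqref{psi} gives the claim when $\Lambda$ is large and $\theta_0$ is small. This fixes $\Lambda$.

If $|z'|\le|z_m|$, take $Q=I$. The first $m-1$ rows of $E$ are $O(\theta)$. As $\nu_m$ and $\tilde\nu_m$ are $1+O(\theta^2)$, the last row is
\[
\tau^{-1}\big[(\tilde\nu-\nu)+\sqrt\eps\,(\tilde\nu+\nu)+O(\theta^2)\big].
\]
The vectors $\tilde\nu\pm\nu$ are orthogonal, so this row has length at least $1/(40\Lambda)$ for small $\theta_0$. By \eqref{psi} the trace is at most $\big(C\theta-\frac1{18}(40\Lambda)^{-2}\big)|z|^{-2}$, and it suffices to decrease $\theta_0$.
\end{proof}

We can now improve the oscillation of $\nu$. It is important that nothing is assumed where the gradient is small.

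\begin{lemma}\label{step}
There is $s=s(m)\in(0,1)$ with the following property. Let $0<\theta\le\theta_0$, $\eps\le\theta_0^2$ and $\lambda>0$, and let $u$ be a regular solution near $T_\theta\overline B_1$. If $|\nu-e_m|\le\theta$ on $T_\theta\overline B_1\cap\{w\ge\lambda\}$, then
\[
|\nu(x)-\nu(y)|\le\theta/2\qquad\text{for all }x,y\in T_\theta\overline B_s\cap\{w\ge\lambda/s\}.
\]
\end{lemma}

\begin{proof}
Write $T=T_\theta$ and $K:=\{x\in\overline B_1:\ w(Tx)\ge\lambda\}$. On $TK$ we have $|P|\le2\theta$ and $w/2\le u_m\le w$, and for any two points of $TK$
\begin{equation}\label{Pnu}
|\nu(x)-\nu(y)|\le|P(x)-P(y)|\le2|\nu(x)-\nu(y)| .
\end{equation}
Fix a unit vector $a\in\R^{m-1}$ and define
\[
f_\pm:=\pm\frac{a\cdot P}{\theta}+\frac{|P|^2}{100\,\theta^2}-\frac{10\lambda}{u_m},\qquad F_\pm(x):=f_\pm(Tx).
\]
By Lemma \ref{lin},
\[
A:D^2f_\pm\ge\frac{|DP|_A^2}{50\,\theta^2}-C|DP|_A|\nabla f_\pm|\ge-C\theta^2|\nabla f_\pm|^2 .
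\]
Since $\theta\le\tau\le1$, this gives, with $A$ evaluated at $Tx$,
\begin{equation}\label{sub}
T^{-1}AT^{-1}:D^2F_\pm\ge-C|\nabla F_\pm|^2\qquad\text{in }K .
\end{equation}
For $\gamma\in(0,1)$ and $L>1$ to be chosen, let $\varphi:=Le^{\gamma\psi}$, with $\varphi(0):=0$, and
\[
\Phi(x,y):=F_+(x)+F_-(y)-\varphi(x-y)-8|x|^2-8|y|^2 .
\]
We claim that $\Phi\le1/4$ on $K\times K$.

If not, let $(x,y)$ be a maximum point and $z:=x-y$. We have
\[
F_+(x)+F_-(y)\le4+\frac{8}{100}-\frac{10\lambda}{w(Tx)}-\frac{10\lambda}{w(Ty)} .
\]
Hence $x$ and $y$ are interior points of $K$, and $\varphi(z)\le4$. Moreover $|P(Tx)-P(Ty)|\ge(\frac14-\frac8{100})\theta$. So $z\ne0$ and, by \eqref{Pnu}, Lemma \ref{matrix} applies to $\nu(Tx)$ and $\nu(Ty)$.

The first order conditions give $|\nabla F_+(x)|+|\nabla F_-(y)|\le C\gamma\varphi/|z|+C$. For the second order conditions, we evaluate $D^2\Phi\le0$ on the vectors $(Se_i,\tilde Se_i)$ and sum over $i$. Since $D^2\varphi=\gamma\varphi\,(D^2\psi+\gamma\nabla\psi\otimes\nabla\psi)$, we get
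\[
SS^t:D^2F_+(x)+\tilde S\tilde S^t:D^2F_-(y)\le\frac{\gamma\varphi}{|z|^2}(C\gamma-c)+C .
\]
By \eqref{sub} and $\varphi\le4$, the left-hand side is at least $-C\gamma^2\varphi/|z|^2-C$. Fixing $\gamma=\gamma(m)$ small, we find $\varphi(z)/|z|^2\le C$. But $\varphi(z)/|z|^2\ge L/4$, which is a contradiction for $L=L(m)$ large. The claim follows.

If $x,y\in\overline B_s$ and $w(Tx),w(Ty)\ge\lambda/s$, the claim gives
\[
\theta^{-1}a\cdot\big(P(Tx)-P(Ty)\big)\le\tfrac14+L(4s)^\gamma+16s^2+40s\le\tfrac12
\]
for small $s$. Since $a$ is arbitrary, we conclude by \eqref{Pnu}.
\end{proof}

\begin{proposition}\label{decay}
There is $\sigma=\sigma(m)\in(0,1/2)$ with the following property. Let $\eps\le\theta_0^2$ and $\lambda>0$, and let $u$ be a regular solution in $B_r(x)$ with $|\nu-\nu(x)|\le\theta_0$ on $B_r(x)\cap\{w\ge\lambda\}$. If $j\geq1$ is an integer and $w(x)\ge\sigma^{-j}\lambda$, then
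\[
|\nu-\nu(x)|\le2^{-j}\theta_0\qquad\text{on }B_{\sigma^jr}(x)\cap\{w\ge\sigma^{-j}\lambda\}.
\]
\end{proposition}

\begin{proof}
Take $\sigma:=s\theta_0/4$. We may assume that $x=0$, $r=2$ and $\nu(0)=e_m$. Let $\theta_i:=2^{-i}\theta_0$ and $\mathcal E_i:=s^iT_{\theta_i}\overline B_1$, so that $\mathcal E_{i+1}\subset s\,\mathcal E_i$. By Lemma \ref{step} and induction, $|\nu-e_m|\le\theta_i$ on $\mathcal E_i\cap\{w\ge s^{-i}\lambda\}$ for $0\le i\le j$. Finally $\mathcal E_j$ contains the ball of radius $s^j\theta_j\ge2\sigma^j$.
\end{proof}

\section{Estimates for the modulus of the stress field}

We start with a weak form of Harnack's inequality for $\rho$, which expresses the conservation of flux.

\begin{lemma}\label{flux}
Let $u$ be a regular solution in $B_r(z)$, with $|\nu-\nu(z)|\le\theta\le1/400$. For all $x,y\in\overline B_{r/10}(z)$,
\[
\max_{\overline B_{r/100}(y)}\log\rho\ \ge\ \log\rho(x)-C\theta-C\eps|\log\eps| .
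\]
\end{lemma}

\begin{proof}
We may assume that $z=0$, $r=1$ and $\nu(0)=e_m$. Let $(a,b):=u(B_{1/10}(x))$. By Lemma \ref{poly}(b), $b-a\ge\eps^Cw(x)$. Let $D\subset\R^{m-1}$ be the ball of radius $1/200$ centred at $y'$. The function $u$ increases along every unit vector whose last component exceeds $\theta$. Hence $u\le a$ on $D\times\{-\frac12\}$ and $u\ge b$ on $D\times\{\frac12\}$.

Let $\mathcal C:=D\times(-\frac12,\frac12)$ and $\Sigma_t:=\{u=t\}\cap\mathcal C$. By the coarea formula and H\"older's inequality on vertical segments,
\[
\int_a^b\int_{\Sigma_t}\rho\,d\HH dt=\int_{\mathcal C\cap\{a<u<b\}}w^p\,dx\ge|D|\,(b-a)^p .
\]
So, for some $t$, the flux of $V$ through $\Sigma_t$ is at least $|D|(b-a)^\eps\ge|D|\,\eps^{C\eps}\rho(x)$.

Along the integral curves of $V$ both $u$ and $x_m$ are strictly increasing, and $|dx'/dx_m|\le2\theta$. These curves therefore map $\Sigma_t$ injectively into $D'\times\{y_m\}\subset\overline B_{1/100}(y)$, where $D'$ is the ball of radius $1/200+2\theta$ centred at $y'$. As $\dv V=0$, the flux is preserved by this map, so it is at most $|D'|\max_{\overline B_{1/100}(y)}\rho$. The lemma follows by taking logarithms.
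\end{proof}

The following is our $\varepsilon$-regularity statement. It holds in every dimension.

\begin{proposition}\label{epsreg}
There are $\delta_1,\beta\in(0,1)$ and $C_1\geq1$, depending only on $m$, with the following property. Let $0<\delta\le\delta_1$ and $\eps\le\delta^4$, and let $u$ be a regular solution in $B_r(x)$ such that
\begin{equation}\label{flat}
|\nu-\nu(x)|\le\theta_0/2\qquad\text{on }B_r(x)\cap\{\rho\ge e^{-\delta}\rho(x)\}.
\end{equation}
Then
\begin{equation}\label{micro}
|\nabla u(y)-\nabla u(x)|\le w(x)/2\qquad\text{if }|y-x|\le\eps^{C_1}r,
\end{equation}
and, if $|y-x|\le\delta^{C_1}r$,
\begin{equation}\label{macro}
\rho(y)\ge e^{-\delta}\rho(x),\qquad |V(y)-V(x)|\le C_1\,\rho(x)\Big(\frac{|y-x|}r\Big)^\beta .
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $x=0$, $r=1$ and $w(0)=1$. Set
\[
\lambda:=e^{-\delta/\eps},\qquad G:=B_{1/2}\cap\{\rho\ge e^{-\delta/2}\}=B_{1/2}\cap\{w\ge\sqrt\lambda\}.
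\]
Since $\delta/\eps\ge\eps^{-3/4}$, we can make $\lambda$ smaller than any fixed power of $\eps$ by decreasing $\delta_1$. By \eqref{flat}, Proposition \ref{decay} applies in $B_{1/2}(y)$, with this $\lambda$, for every $y\in G$.

\smallskip
\emph{Step 1: a small scale.} Let $J$ be the least integer with $2^{-J}\le\eps^{C_0}$, and let $\ell:=\sigma^J/8\ge\eps^C$. For small $\delta_1$ we have $\sigma^{-J}\lambda\le\eps^{C_0}\sqrt\lambda$. Let $y\in G$ and choose coordinates with $\nu(y)=e_m$. By Proposition \ref{decay}, at each point of $B_{4\ell}(y)$ either $w\le\eps^{C_0}w(y)$ or $|\nabla'u|\le\eps^{C_0}w$. Lemma \ref{poly}(c) gives
\begin{equation}\label{s1}
|\nabla u-\nabla u(y)|\le w(y)/2\quad\text{in }B_\ell(y),\qquad y\in G .
\end{equation}
This contains \eqref{micro}.

\smallskip
\emph{Step 2: H\"older continuity of $\nu$.} Define $\gamma$ by $\sigma^{2\gamma}=1/2$. We claim that
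\begin{equation}\label{s2}
|\nu(z)-\nu(y)|\le C|z-y|^\gamma\qquad\text{for }y\in G,\ z\in G\cup B_{\ell^2}(y).
\end{equation}
By \eqref{s1}, $w\ge\lambda$ in $B_\ell(y)$. So $|\nu-\nu(y)|\le\theta_0$ in this whole ball, and Proposition \ref{decay} applies there with an arbitrarily small threshold. For $|z-y|<\ell^2$ it gives $|\nu(z)-\nu(y)|\le C(|z-y|/\ell)^{2\gamma}\le C|z-y|^\gamma$.

Now let $z\in G$ with $\ell^2\le|z-y|<\sigma/2$, the case of larger distances being trivial. Let $j\le J$ be the largest integer with $|z-y|<\sigma^j/2$. Then $|z-y|\ge c\sigma^{2j}$, and Proposition \ref{decay} in $B_{1/2}(y)$ gives $|\nu(z)-\nu(y)|\le2^{-j}\le C|z-y|^\gamma$.

\smallskip
\emph{Step 3: a chain of balls.} We claim that, if $\overline B_R(y)\subset G$ and $R\le c_1(m)$, then
\begin{equation}\label{s3}
\log\rho(z)\ge\log\rho(y)-CR^\gamma-\sqrt\eps\qquad\text{for }z\in\partial B_R(y).
\end{equation}
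Let $r_i:=(\frac9{10})^iR$ and $z_i:=z+(\frac9{10})^i(y-z)$. Then $B_{r_i}(z_i)\subset B_R(y)$ and $|z_{i+1}-z_i|=r_i/10$. By \eqref{s2}, Lemma \ref{flux} applies in $B_{r_i}(z_i)$ with $\theta=Cr_i^\gamma$. Starting from $y_0:=y$, it provides points $y_{i+1}\in\overline B_{r_i/100}(z_{i+1})\subset B_{r_{i+1}/10}(z_{i+1})$ with
\[
\log\rho(y_{i+1})\ge\log\rho(y_i)-Cr_i^\gamma-C\eps|\log\eps| .
\]
After at most $C|\log\eps|$ steps we have $|z-y_i|<\ell$, and then $\rho(z)\ge2^{-\eps}\rho(y_i)$ by \eqref{s1}. The total loss is at most $CR^\gamma+C\eps|\log\eps|^2$, which proves \eqref{s3} for small $\delta_1$.

\smallskip
\emph{Step 4: conclusion.} We may take $c_1<1/2$. Let $R\le c_1$ be the largest radius with $\overline B_R\subset G$. If $R<c_1$, then $\log\rho=-\delta/2$ at some point of $\partial B_R$, and \eqref{s3} gives $\delta/2\le CR^\gamma+\delta^2$. In either case $R\ge2\delta^{C_1}$ for $C_1$ large. This proves the first inequality in \eqref{macro}.

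For $|y|\le R/2$ we apply \eqref{s3} to $B_{|y|}(0)$ and to $B_{|y|}(y)$, and obtain
\[
|\log\rho(y)|\le C|y|^\gamma+\sqrt\eps .
\]
Let $C_2=C_2(m)$ be large. If $|y|\ge\eps^{C_2}$, the last term is at most $|y|^{1/(2C_2)}$. If $|y|<\eps^{C_2}$, then $4|y|<\ell^2$. In this case \eqref{s1}, \eqref{s2} and Lemma \ref{poly}(a) in $B_{4|y|}$ give
\[
|\nabla u(y)-\nabla u(0)|\le\eps^{-C}|y|^{\frac\gamma{m+1}}\le|y|^{\frac\gamma{2m+2}} .
\]
Thus $|\rho(y)-1|\le C|y|^\beta$ in both cases, for some $\beta\in(0,\gamma]$. Together with \eqref{s2}, this proves the second inequality in \eqref{macro}.
\end{proof}

\section{Flatness via the Bernstein theorem}

We now show that \eqref{flat} always holds at a definite scale. We use the Bernstein theorem in the following form, see \cite{Si} and \cite[Chapter 17]{Gi}.

\medskip
\noindent\textbf{(B)} \emph{Let $m\le8$ and let $E\subset\R^m$ minimize perimeter with respect to compactly supported perturbations. If $E$ and its complement have positive measure and $\partial_m\chi_E\ge0$, then $E$ is a half-space.}

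\medskip
\noindent For $m\le7$ the monotonicity is not needed. For $m=8$ we recall why it excludes a singular blow-down cone. Such a cone would be smooth outside its vertex. On its link, $\nu_m\ge0$ would solve $\Delta\nu_m+|\mathrm{II}|^2\nu_m=0$, so the cone would be either flat or a cylinder. Neither has an isolated singularity.

Given $\delta>0$ and a regular solution near $\overline B_1$, let $R_\delta(x)$ be the largest $r\le1-|x|$ for which \eqref{flat} holds.

\begin{proposition}\label{scale}
Let $m\le8$. There are $\delta\in(0,\delta_1]$ and $c>0$, depending only on $m$, with the following property. If $\eps\le\delta^4$ and $u$ is a regular solution near $\overline B_1$, with $u_m>0$ and $\rho\le1$ in $B_1$, then
\[
R_\delta(x)\ge c\,(1-|x|)\,\rho(x)^{1/\delta}\qquad\text{for all }x\in B_1 .
\]
\end{proposition}

\begin{proof}
Suppose not. Then for each large integer $k$, with $\delta=1/k$, there are $\eps\le k^{-4}$ and a solution $u$ such that
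\[
M:=\sup_{x\in B_1}\frac{(1-|x|)\,\rho(x)^k}{R_\delta(x)}\ge8k .
\]
The supremum is finite because $\nu$ is uniformly continuous. We omit the index $k$ from $\eps,u,w,\nu,\rho,V$, and we pass to subsequences without comment.

\smallskip
\emph{Step 1: blow-up.} Pick a point where the quotient is at least $M/2$. Translate it to the origin and rescale so that $R_\delta(0)=\rho(0)=1$. The new solution is defined in $B_{4k}$ and
\begin{equation}\label{pick}
R_\delta(x)\ge\tfrac14\rho(x)^k\qquad\text{in }B_{2k}.
\end{equation}
Since $R_\delta(0)=1$, there is $y_k\in B_2$ with
\begin{equation}\label{bad}
\rho(y_k)\ge e^{-1/k},\qquad|\nu(y_k)-\nu(0)|>\theta_0/2 .
\end{equation}
Let $x\in B_{2k}$. If $|x|\le\frac14k^{-C_1}\rho(x)^k$, then \eqref{pick} and \eqref{macro} give $1=\rho(0)\ge e^{-1/k}\rho(x)$. Hence $\rho(x)^k\le\max\{e,4k^{C_1}|x|\}$, and so
\begin{equation}\label{one}
\sup_{B_{2k}}\rho\le(8k^{C_1+1})^{1/k}\longrightarrow1 .
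\end{equation}

In Steps 2--4, $z_k$ denotes either the sequence $0$ or the sequence $y_k$, and we assume that $z_k\to\bar z$ and $\nu(z_k)\to\bar\nu$. By \eqref{pick}, $R_\delta(z_k)\ge1/11$.

\smallskip
\emph{Step 2: choice of a level set.} Let
\[
r_k:=\eps^{C_1}/11,\qquad \mu_k:=e^{-1/(2k\eps)}w(z_k),\qquad I_k:=\big(u(z_k),\,u(z_k)+r_kw(z_k)/4\big).
\]
By the coarea formula there is $t\in I_k$ such that $\Sigma_k:=\{u=t\}\cap B_{2k}$ satisfies
\[
\eta_k:=\HH\big(\Sigma_k\cap\{w<\mu_k\}\big)\le\frac{\mu_k|B_{2k}|}{|I_k|}\le\frac{Ck^me^{-1/(2k\eps)}}{r_k}.
\]
As $k\le\eps^{-1/4}$, we have $\eta_k=o(r_k^{m-1})$. Let $E_k:=\{u>t\}\cap B_{2k}$, whose inner normal along $\Sigma_k$ is $\nu$. By \eqref{micro}, for $|h|<r_k$ the point $z_k+h$ lies in $E_k$ if $\nu(z_k)\cdot h>3r_k/4$, and lies outside $E_k$ if $\nu(z_k)\cdot h<-3r_k/4$. Therefore
\begin{equation}\label{seed}
|E_k\cap B_{r_k}(z_k)|\ge cr_k^m,\qquad|B_{r_k}(z_k)\setminus E_k|\ge cr_k^m .
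\end{equation}
Where $w\ge\mu_k$ we have $\rho\ge e^{-2/k}$. So, for every Lipschitz function $0\le\zeta\le1$ with compact support in $B_{2k}$, the divergence theorem gives
\begin{equation}\label{cal}
\int_{\Sigma_k}\zeta\,d\HH\le e^{2/k}\int_{\Sigma_k}\zeta\rho\,d\HH+\eta_k=-e^{2/k}\int_{E_k}V\cdot\nabla\zeta\,dx+\eta_k .
\end{equation}

\smallskip
\emph{Step 3: the limit is a half-space.} Let $v(r):=|E_k\cap B_r(z_k)|$. Letting $\zeta$ tend to the characteristic function of $B_r(z_k)$ in \eqref{cal}, and using \eqref{one}, we get
\[
\HH(\Sigma_k\cap B_r(z_k))\le2v'(r)+\eta_k\qquad\text{for a.e. }r<k .
\]
In particular the perimeters are locally bounded, and $E_k\to E$ in $L^1_{loc}(\R^m)$. The isoperimetric inequality gives $v^{(m-1)/m}\le C(v'+\eta_k)$. For $r\ge r_k$ the term $\eta_k$ can be absorbed, by \eqref{seed}, and hence $v(r)\ge c(r-r_k)^m$. The same argument applies to the complement of $E_k$, since $\int V\cdot\nabla\zeta=0$. Thus $E$ and its complement have positive measure in every ball centred at $\bar z$.

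Let $F$ be a set of locally finite perimeter that differs from $E$ in a bounded set, and let $\zeta=1$ on a neighbourhood of the closure of this set. As $V$ is locally bounded, uniformly in $k$, and $E=F$ where $\nabla\zeta\ne0$, we obtain from \eqref{cal} and \eqref{one}
\[
\int\zeta\,d|D\chi_E|\le\liminf_{k\to\infty}\Big(-\int_FV\cdot\nabla\zeta\,dx\Big)=\liminf_{k\to\infty}\int\zeta\,V\cdot dD\chi_F\le\int\zeta\,d|D\chi_F| .
\]
So $E$ minimizes perimeter. Moreover $\partial_m\chi_E\ge0$, because $u_m>0$. By (B), $E$ is a half-space, and $\bar z\in\partial E$. We call $\omega$ its inner normal.

\smallskip
\emph{Step 4: the normal of the half-space.} We apply Proposition \ref{decay} in $B_{1/11}(z_k)$, with $\lambda=e^{-1/(k\eps)}w(z_k)$ and $j=3$. For large $k$ it gives $|\nu-\nu(z_k)|\le\theta_0/8$ on $B_{\sigma^3/11}(z_k)\cap\{w\ge\mu_k\}$. Take $0\le\zeta\le1$ with compact support in $B_{\sigma^3/11}(\bar z)$ and $\zeta(\bar z)=1$. Then
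\[
\nu(z_k)\cdot\int_{\Sigma_k}\zeta\,\nu\,d\HH\ge\big(1-\tfrac12(\theta_0/8)^2\big)\int_{\Sigma_k}\zeta\,d\HH-2\eta_k .
\]
The left-hand side converges to $\bar\nu\cdot\omega\int_{\partial E}\zeta\,d\HH$. By lower semicontinuity of the perimeter we get $\bar\nu\cdot\omega\ge1-\frac12(\theta_0/8)^2$, that is, $|\bar\nu-\omega|\le\theta_0/8$.

\smallskip
\emph{Step 5: conclusion.} The sets $E_k$ built at $0$ and at $y_k$ are superlevel sets of the same function, so one contains the other. The two limit half-spaces are then nested and have the same inner normal. By Step 4, $\limsup_k|\nu(y_k)-\nu(0)|\le\theta_0/4$, which contradicts \eqref{bad}.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{Main}]
We first show that, if $u$ is $p$-harmonic near $\overline B_r(x)\subset\R^n$, then
\begin{equation}\label{hold}
r^\alpha[V]_{C^{0,\alpha}(B_{r/2}(x))}\le C\sup_{B_r(x)}|V| .
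\end{equation}
Let $m=n+1$ and let $\delta$ be as in Proposition \ref{scale}. For $p\in[1+\delta^4,2]$ the estimate is classical. Indeed, the $C^{1,\gamma}$ bounds of \cite{DiB,Lew,Tol} are uniform for $p$ in compact subsets of $(1,\infty)$, see \cite[Lemma 2.5]{DP}, and $\xi\mapsto|\xi|^{p-2}\xi$ is H\"older continuous of exponent $p-1$.

Let $p\le1+\delta^4$. By scaling and Lemma \ref{approx}, it suffices to bound $[V]_{C^{0,\alpha}(B_{1/2})}$ for a regular solution as in Proposition \ref{scale}. We take $\alpha\le\min\{\beta,\delta,1/3\}$. Let $x,y\in B_{1/2}$ with $\rho(y)\le\rho(x)$. By Proposition \ref{scale}, \eqref{flat} holds with $r=c\rho(x)^{1/\delta}$, and $\rho(x)\le Cr^\alpha$. If $|x-y|\le\delta^{C_1}r$, then \eqref{macro} gives
\[
|V(x)-V(y)|\le C_1\rho(x)\big(|x-y|/r\big)^\alpha\le C|x-y|^\alpha .
\]
Otherwise $|V(x)-V(y)|\le2\rho(x)\le Cr^\alpha\le C|x-y|^\alpha$. This proves \eqref{hold}.

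Now let $u$ be as in the theorem. Let $y$ maximize $(7/8-|\cdot|)^n|V|$ on $\overline B_{7/8}$ and put $d:=7/8-|y|$. Then $|V|\le2^n|V(y)|$ in $B_{d/2}(y)$. By \eqref{hold}, $|V|\ge|V(y)|/2$ in $B_{cd}(y)$. Hence
\[
\sup_{B_{3/4}}|V|\le Cd^n|V(y)|\le C\int_{B_1}|V|\,dx,
\]
and we conclude by \eqref{hold} and a covering argument.
\end{proof}

In the next three proofs the constants may depend on $p$, on the data and on $\sup|\nabla u|$. We keep the notation $w=|\nabla u|$ and set $Z:=\{w=0\}$.

\begin{proof}[Proof of Theorem \ref{Smooth}]
The Liouville statement follows by letting $r\to\infty$ in \eqref{hold}.

For the smoothness let $N:=\alpha/(p-1)$, and work in a compact subset of the domain. By Theorem \ref{Main}, $w\le C\dist(\cdot,Z)^N$. For the same reason, if $x\notin Z$, then $|\nabla u-\nabla u(x)|\le w(x)/2$ in the ball centred at $x$ of radius $r_x=c\,w(x)^{1/N}$. After rescaling, the equation is uniformly elliptic with smooth structure in this ball. Schauder estimates give, for $1\le j<N+1$,
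\begin{equation}\label{Dj}
|D^ju(x)|\le Cw(x)\,r_x^{1-j}\le Cr_x^{N+1-j}\le C\dist(x,Z)^{N+1-j}.
\end{equation}
Let $2\le j<N+1$, and suppose that $u\in C^{j-1}$ with $D^{j-1}u=0$ on $Z$. By \eqref{Dj}, $D^{j-1}u=o(\dist(\cdot,Z))$, so $D^ju$ exists and vanishes on $Z$. It is continuous, again by \eqref{Dj}. The result follows by induction.
\end{proof}

To reach the boundary we only need the following lower bound for the scale at which the equation is nondegenerate.

\begin{lemma}\label{nondeg}
Let $2\le n\le7$, let $\Omega$ be of class $C^2$, and let $f\in L^q(\Omega)$ with $n<q<\infty$. Let $u$ solve \eqref{EP} under the Dirichlet or the Neumann condition, and let $N>0$ satisfy $N(p-1)<\min\{\alpha,1-n/q\}$. Then there is $c>0$ such that, for all $x\in\overline\Omega\setminus Z$,
\[
|\nabla u-\nabla u(x)|\le w(x)/2\quad\text{in }B_{2r_x}(x)\cap\overline\Omega,\qquad\text{where } r_x:=c\,w(x)^{1/N}.
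\]
\end{lemma}

\begin{proof}
For $x\in\overline\Omega$ and $r,h>0$, the function $v(y):=(u(x+ry)-u(x))/(rh)$ solves $-\Delta_pv=g$ in $D:=(\Omega-x)/r$, with
\[
\|g\|_{L^q(D)}=r^{1-n/q}h^{1-p}\|f\|_{L^q(\Omega)} .
\]
Suppose that $r$ is small, $\|g\|_{L^q}\le1$ and $|\nabla v|\le1$ in $B_1\cap D$. Then the local form of the boundary estimates of \cite{Lieb} (see also \cite{Ant}) bounds $\nabla v$ in $C^{0,\gamma}(B_{3/4}\cap D)$ for some $\gamma>0$, uniformly in $x,r,h$.

We claim that there are $\kappa,\eta\in(0,1)$ such that
\begin{equation}\label{impr}
\sup_{B_1\cap D}|\nabla v|\le1,\quad\max\{r,\|g\|_{L^q},|\nabla v(0)|\}\le\eta\qquad\Longrightarrow\qquad\sup_{B_\kappa\cap D}|\nabla v|\le\kappa^N .
\end{equation}
Consider a sequence satisfying these assumptions with $\eta\to0$. Along a subsequence the domains converge locally in $C^2$ to $H$, which is either $\R^n$ or a half-space whose closure contains the origin. The functions converge in $C^1$ to a $p$-harmonic function $v_\infty$ in $B_{2/3}\cap H$, with $|\nabla v_\infty|\le1$ and $\nabla v_\infty(0)=0$. On $\partial H$, either $v_\infty$ is constant or its normal derivative vanishes. By odd or even reflection it extends to a $p$-harmonic function in $B_{2/3}$, and \eqref{hold} gives
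\[
|\nabla v_\infty(y)|\le(C|y|^\alpha)^{1/(p-1)} .
\]
We fix $\kappa$, independently of the sequence, so that this is at most $\kappa^N/2$ for $|y|\le\kappa$. Then \eqref{impr} holds for small $\eta$.

Let $r_j:=\kappa^j\eta$ and $h_j:=Lr_j^N$, with $L$ so large that $w\le h_0$ and $r_0^{1-n/q}h_0^{1-p}\|f\|_{L^q}\le\eta$. The last inequality persists for all $j$, because $N(p-1)<1-n/q$. Given $x\notin Z$, let $j$ be the first index with $w(x)>\eta h_j$. By \eqref{impr} and induction, $w\le h_j$ in $B_{r_j}(x)\cap\Omega$. So $w(x)$ is comparable to $r_j^N$. The function $v$ with $r=r_j$ and $h=h_j$ satisfies $|\nabla v(0)|>\eta$, and the uniform H\"older bound for $\nabla v$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Global}]
We apply Lemma \ref{nondeg} with $N=1$ in case (i), and with $N=k+2$ and $q=2n$ in case (ii). For $x\in\overline\Omega\setminus Z$, let $v$, $g$, $D$ be as in its proof, with $r=r_x$ and $h=w(x)$. In $B_2\cap D$ the gradient of $v$ stays within $1/2$ of a unit vector. So $v$ solves a uniformly elliptic quasilinear equation with smooth structure, and either $v$ is constant on $\partial D$ or its normal derivative vanishes there. The source $g$ is bounded in $L^q$, respectively in $C^{k,\mu}$, uniformly in $x$. By the classical theory \cite{ADN,LU}, $v$ is uniformly bounded in $W^{2,q}(B_1\cap D)$, respectively in $C^{k+2,\mu}(B_1\cap\overline D)$.

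\smallskip
(i) Scaling back, $\int_{B_{r_x}(x)\cap\Omega}|D^2u|^q\le Cr_x^n$. By Vitali's lemma we can cover $\Omega\setminus Z$ with countably many of these balls, in such a way that the balls $B_{r_x/5}(x)$ are disjoint. Hence $D^2u\in L^q(\Omega\setminus Z)$. The truncations $(|u_i|-t)_+\operatorname{sgn}u_i$ vanish near $Z$, so they are bounded in $W^{1,q}(\Omega)$, uniformly in $t>0$. Letting $t\to0$ we get $u_i\in W^{1,q}(\Omega)$.

\smallskip
(ii) Scaling back, we obtain \eqref{Dj} for $1\le j\le k+2$. As in the proof of Theorem \ref{Smooth}, it follows that $u\in C^{k+2}(\overline\Omega)$ and that $D^{k+2}u=0$ on $Z$. Moreover
\[
|D^{k+2}u(x)|\le Cr_x,\qquad[D^{k+2}u]_{C^{0,\mu}(B_{r_x}(x)\cap\overline\Omega)}\le Cr_x^{1-\mu}\le C .
\]
Set $r_x:=0$ on $Z$, and let $x,y\in\overline\Omega$ with $r_y\le r_x$. If $|x-y|<r_x$ we use the second bound, and otherwise we use the first one at both points. In either case $|D^{k+2}u(x)-D^{k+2}u(y)|\le C|x-y|^\mu$.
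\end{proof}

\begin{proof}[Proof of Corollary \ref{Calib}]
Let $u_p$ be the $p$-harmonic function with boundary values $g$. By minimality, $\int_\Omega|V_p|^{p/(p-1)}=\int_\Omega|\nabla u_p|^p\le\int_\Omega|\nabla g|^p$, which is bounded for $p\le2$. Thus, along a sequence, $V_p$ converges weakly in every $L^s(\Omega)$, $s<\infty$, to a divergence free field $z$ with $|z|\le1$. By Theorem \ref{Main} the convergence is locally uniform and $z\in C^{0,\alpha}_{loc}$. Next,
\[
\int_\Omega V_p\cdot\nabla g=\int_\Omega|\nabla u_p|^p\ge p\int_\Omega|\nabla u_p|-(p-1)|\Omega| ,
\]
so $\int_\Omega z\cdot\nabla g$ is at least the infimum in the statement. Conversely, $\int_\Omega z\cdot\nabla g=\int_\Omega z\cdot\nabla v\le\int_\Omega|\nabla v|$ for every admissible $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Eight}]
It is enough to consider $n=8$. For $(x,y)\in\R^4\times\R^4$ write $s=|x|$ and $t=|y|$. We use the function $h:=s^4-t^4$, with which De Philippis and Paolini \cite{DPP} proved the minimality of the Simons cone. A direct computation gives
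\begin{equation}\label{simons}
|\nabla h|^{2-p}\Delta_ph=12\,(s^2-t^2)\,\frac{(s^2-t^2)^2+(p-1)(s^4+t^4)}{s^4-s^2t^2+t^4}.
\end{equation}
Let $u_p$ be the $p$-harmonic function in $B_1$ with boundary values $h$. By uniqueness it is invariant under $O(4)\times O(4)$ and changes sign when $x$ and $y$ are exchanged. Hence $\nabla u_p(0)=0$, and $u_p=0$ on $\{s=t\}$. By \eqref{simons} and the comparison principle, $u_p\ge h$ in $\{s>t\}$. Therefore $\sup_{B_r}|\nabla u_p|\ge r^3$. The bound in $L^1$ follows from $\int|\nabla u_p|^p\le\int|\nabla h|^p$.

Suppose that $u_p$ is of class $C^4$ near the origin. Since $u_p\ge h$ in $\{s>t\}$, its Taylor expansion has a first nonzero homogeneous term of degree at most $4$. This term is a locally uniform limit of rescalings of $u_p$, so it is $p$-harmonic. By the symmetries it is a multiple of $s^2-t^2$ or of $s^4-t^4$. The first function is $p$-harmonic only for $p=2$, and by \eqref{simons} the second one never is.
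\end{proof}

\begin{thebibliography}{99}

\bibitem{ADN} S. Agmon, A. Douglis, L. Nirenberg, Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions. I, \emph{Comm. Pure Appl. Math.} 12 (1959), 623--727.

\bibitem{AC} L. Ambrosio, X. Cabr\'e, Entire solutions of semilinear elliptic equations in $\R^3$ and a conjecture of De Giorgi, \emph{J. Amer. Math. Soc.} 13 (2000), 725--739.

\bibitem{Ant} C. A. Antonini, Local and global $C^{1,\beta}$-regularity for uniformly elliptic quasilinear equations of $p$-Laplace and Orlicz-Laplace type, arXiv:2601.07140.

\bibitem{BDW} A. Kh. Balci, L. Diening, M. Weimar, Higher order Calder\'on-Zygmund estimates for the $p$-Laplace equation, \emph{J. Differential Equations} 268 (2020), 590--635.

\bibitem{CiMa} A. Cianchi, V. G. Maz'ya, Second-order two-sided estimates in nonlinear elliptic problems, \emph{Arch. Ration. Mech. Anal.} 229 (2018), 569--599.

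\bibitem{DS} L. Damascelli, B. Sciunzi, Regularity, monotonicity and symmetry of positive solutions of $m$-Laplace equations, \emph{J. Differential Equations} 206 (2004), 483--515.

\bibitem{DP} D. Danielli, A. Petrosyan, Full regularity of the free boundary in a Bernoulli-type problem in two dimensions, \emph{Math. Res. Lett.} 13 (2006), 667--681.

\bibitem{DKM} C. De Filippis, T. Kuusi, G. Mingione, Nonlinear Calder\'on-Zygmund theorems, arXiv:2612.00590.

\bibitem{DPP} G. De Philippis, E. Paolini, A short proof of the minimality of Simons cone, \emph{Rend. Semin. Mat. Univ. Padova} 121 (2009), 233--241.

\bibitem{DiB} E. DiBenedetto, $C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations, \emph{Nonlinear Anal.} 7 (1983), 827--850.

\bibitem{ES} L. C. Evans, O. Savin, $C^{1,\alpha}$ regularity for infinity harmonic functions in two dimensions, \emph{Calc. Var. Partial Differential Equations} 32 (2008), 325--347.

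\bibitem{ESp} L. C. Evans, J. Spruck, Motion of level sets by mean curvature. I, \emph{J. Differential Geom.} 33 (1991), 635--681.

\bibitem{Gi} E. Giusti, \emph{Minimal Surfaces and Functions of Bounded Variation}, Birkh\"auser, 1984.

\bibitem{GuMo} U. Guarnotta, S. Mosconi, A general notion of uniform ellipticity and the regularity of the stress field for elliptic equations in divergence form, \emph{Anal. PDE} 16 (2023), 1955--1988.

\bibitem{ISV} F. Iandoli, G. Spadaro, D. Vuono, Local bounds for nonlinear higher-order vector fields for the $p$-Laplace equation, arXiv:2602.01926.

\bibitem{IL} H. Ishii, P.-L. Lions, Viscosity solutions of fully nonlinear second-order elliptic partial differential equations, \emph{J. Differential Equations} 83 (1990), 26--78.

\bibitem{IM} T. Iwaniec, J. J. Manfredi, Regularity of $p$-harmonic functions on the plane, \emph{Rev. Mat. Iberoamericana} 5 (1989), 1--19.

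\bibitem{Ju} P. Juutinen, $p$-harmonic approximation of functions of least gradient, \emph{Indiana Univ. Math. J.} 54 (2005), 1015--1029.

\bibitem{KS} E. Kauranen, J. Siltakoski, Entire $p$-harmonic functions with an isolated critical point and failure of $C^1$-regularity of the natural gradient, arXiv:2609.29122.

\bibitem{KN} B. Kotschwar, L. Ni, Local gradient estimates of $p$-harmonic functions, $1/H$-flow, and an entropy formula, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 42 (2009), 1--36.

\bibitem{LU} O. A. Ladyzhenskaya, N. N. Ural'tseva, \emph{Linear and Quasilinear Elliptic Equations}, Academic Press, 1968.

\bibitem{LL} S.-C. Lee, T. Lee, The $C^{p'}$-regularity conjecture near $p=2$, arXiv:2609.09966.

\bibitem{Lew} J. L. Lewis, Regularity of the derivatives of solutions to certain degenerate elliptic equations, \emph{Indiana Univ. Math. J.} 32 (1983), 849--858.

\bibitem{Lieb} G. M. Lieberman, Boundary regularity for solutions of degenerate elliptic equations, \emph{Nonlinear Anal.} 12 (1988), 1203--1219.

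\bibitem{MWZ} D. Ma, P. Wang, H. Zhu, The $C^{p'}$-regularity conjecture at large exponents, arXiv:2612.05326.

\bibitem{MSTU} J. J. Manfredi, A. Sobral, E. V. Teixeira, J. M. Urbano, Higher-order estimates for $p$-harmonic functions in the plane, arXiv:2611.24842.

\bibitem{MRS} J. M. Maz\'on, J. D. Rossi, S. Segura de Le\'on, Functions of least gradient and $1$-harmonic functions, \emph{Indiana Univ. Math. J.} 63 (2014), 1067--1084.

\bibitem{MeRS} C. Mercuri, G. Riey, B. Sciunzi, A regularity result for the $p$-Laplacian near uniform ellipticity, \emph{SIAM J. Math. Anal.} 48 (2016), 2059--2075.

\bibitem{MMS} L. Montoro, L. Muglia, B. Sciunzi, Optimal second order boundary regularity for solutions to $p$-Laplace equations, arXiv preprint, May 2023.

\bibitem{Mo} R. Moser, The inverse mean curvature flow and $p$-harmonic functions, \emph{J. Eur. Math. Soc.} 9 (2007), 77--83.

\bibitem{Oh} J. Oh, Sharp regularity of $p$-harmonic functions near $p=2$, arXiv:2612.13058.

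\bibitem{OAI} OpenAI, Uniform interior $C^{1,\alpha}$ estimates for infinity-harmonic functions, preprint, 2026, github.com/openai/math.

\bibitem{Si} J. Simons, Minimal varieties in Riemannian manifolds, \emph{Ann. of Math.} 88 (1968), 62--105.

\bibitem{Tol} P. Tolksdorf, Regularity for a more general class of quasilinear elliptic equations, \emph{J. Differential Equations} 51 (1984), 126--150.

\end{thebibliography}

\end{document}
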